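\documentclass[a4paper,11pt,reqno]{amsart}

\usepackage{amssymb}
\usepackage{a4wide}

\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cX}{\mathcal X}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title[Global null controllability of the Navier--Stokes equations]{Small-time global null controllability of the Navier--Stokes equations in a channel with no-slip walls}
\author{Claude}
\date{Autonomous unpublished manuscript}

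\begin{abstract}
We study the incompressible Navier--Stokes equations in a rectangle or in a three-dimensional box, with the no-slip condition on two opposite walls and controls on the rest of the boundary. We prove that every state of finite energy can be steered exactly to rest, or to any Poiseuille flow, in any positive time. This answers a question of J.-L.~Lions in this geometry, where the result was known only with an additional force distributed in the fluid. The reference trajectories are rest-to-rest shear flows, switched off by the flatness approach. Nesting many of them, on separated time scales, makes the small radius of analyticity created by the free evolution sufficient to overcome the instability of the boundary layers.
\end{abstract}

\keywords{Navier--Stokes equations; no-slip condition; global null controllability; boundary layer; flatness}

\maketitle

\section{Introduction}

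At the end of the 1980s, J.-L.~Lions asked whether a viscous incompressible fluid can be driven from an arbitrary state to rest, or close to a prescribed state, in an arbitrary time, by acting on a part of the boundary while the fluid sticks to the remaining part \cite{Lions}. The local question is well understood \cite{FGIP,Ima}. For large data, Coron's return method gave positive answers when there is no uncontrolled boundary \cite{CF,FI}, and when the no-slip condition is replaced by Navier's condition \cite{Coron,CMS}. With the no-slip condition, the fast flows used in that method create boundary layers which can be strongly unstable \cite{Grenier}. The small-time global results that we know of all involve an additional force acting in the whole fluid \cite{CMSZ,GIP06,GIP12,LSZ}.

The closest one is due to Coron, Marbach, Sueur and Zhang \cite{CMSZ}. They considered a rectangle, controlled at its left and right sides, with the no-slip condition on the two other sides. They proved that any state can be steered to rest in any time with the help of a ``phantom'' force, which can be made arbitrarily small in $L^1(0,T;H^m)$ for any given $m$. The result was extended to a cylinder in \cite{LSZ}. Whether the force can be taken equal to zero was left open. We prove that it can, in a rectangle and in a box.

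Let $d\in\{2,3\}$, $L>0$ and $\Omega=(0,L)^{d-1}\times(-1,1)$. A point of $\Omega$ is written $(x,y)$ with $y\in(-1,1)$, and $e_1,\dots,e_d$ is the canonical basis. The system under study is
\begin{align}
u_t+(u\cdot\nabla)u-\Delta u+\nabla p&=0 &&\text{in }(0,T)\times\Omega,\label{A1}\\
\dv u&=0&&\text{in }(0,T)\times\Omega,\label{A2}\\
u&=0&&\text{for }y=\pm1,\label{A3}\\
u(0)&=u_0&&\text{in }\Omega.\label{A4}
\end{align}
As in \cite{CMSZ}, no condition is imposed on the lateral boundary $\Gamma_c=\partial\Omega\cap\{|y|<1\}$: the control is the trace of $u$ on $\Gamma_c$. The viscosity and the half-width of the channel have been set to $1$ by scaling.

We write $H(\Omega)$ for the space of divergence-free fields tangent to the walls, that is, of those $u\in L^2(\Omega)^d$ which are orthogonal to $\nabla q$ for all $q\in H^1(\Omega)$ vanishing on $\Gamma_c$. A solution of \eqref{A1}-\eqref{A4} is a field $u\in C_w([0,T];L^2(\Omega)^d)\cap L^2(0,T;H^1(\Omega)^d)$ which satisfies \eqref{A2}-\eqref{A4}, and satisfies \eqref{A1} in the sense of distributions for some $p$. We shall prove the following

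\begin{theorem}\label{thm1}
Let $d\in\{2,3\}$, $L>0$, $T>0$ and $u_0\in H(\Omega)$. Let $\bar U$ be an even polynomial with $\bar U(1)=0$. Then \eqref{A1}-\eqref{A4} has a solution such that
\[
u(T,x,y)=\bar U(y)e_1\quad\text{in }\Omega .
\]
Given $t_*\in(0,T)$, this solution can be chosen in $L^4(t_*,T;L^\infty(\Omega)^d)$.
\end{theorem}

The choice $\bar U=0$ gives the small-time global null controllability, and $\bar U=c(1-y^2)$ gives the Poiseuille flows. The last assertion places the trajectory in Serrin's class after an arbitrarily short time, also when $d=3$.

We now outline the proof. Two of its steps use a technique from the work of Martin, Rosier and Rouchon on one-dimensional parabolic equations \cite{MRR} (see also \cite{LMR}). There, one first lets the equation regularize the state. One then writes the trajectory as a series in the derivatives of a scalar function, the flat output, and brings it to rest by multiplying this function by a Gevrey cut-off. In our problem the free evolution makes the state analytic in $x$, with a small radius $r$. The flat system is that of the shear flows $U(t,y)e_1$ driven by a pressure drop,
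\begin{equation}\label{A5}
U_t-U_{yy}=P(t),\qquad U(t,\pm1)=0,
\end{equation}
which has the solutions
\begin{equation}\label{A6}
U[z](t,y)=\sum_{i\ge1}z^{(i)}(t)g_i(y),\qquad g_i(y)=\frac{1-y^{2i}}{(2i)!}\cdot
\end{equation}
We use \eqref{A6} to pass from rest to $\bar U$, and to switch off \emph{pulses}. A pulse is a rest-to-rest shear flow which shifts the core of the fluid by a distance $\ell$ in a very short time $\tau$ and then shifts it back.

The use of such back-and-forth shear flows is due to \cite{CMSZ}, as is the basic estimate: their boundary layers amplify the horizontal frequency $k$ by at most $e^{C\ell|k|}$. A pulse therefore uses up an amount $C\ell$ of the radius of analyticity. To bring every fluid particle to the control region one needs $\ell\approx L$, which is far too large compared with $r$. We get around this by two observations.
\begin{enumerate}
\item If the flow accelerates during the outward shift, then the boundary layer is concave, and the loss of radius during that shift is \emph{arbitrarily small}.
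\item A long shift can be split into $M$ pulses with $\ell\approx L/M$, each one inserted at the turning point of the previous one and run on a much shorter time scale. The losses of the $M$ return shifts then \emph{do not add up}. Indeed, an inner pulse only has to be accurate in a norm without analytic weight, since the outer pulse is fixed when its time scale is chosen.
\end{enumerate}
It is then enough to have $CL/M\le r$.

The first observation rests on Rayleigh's criterion. Much finer (Gevrey) stability estimates for concave layers in dimension two were obtained in \cite{GMM}; we need only a weak statement, which we prove directly. Since a localized control is not analytic, we ask for analyticity only near the walls, an idea from the theory of the inviscid limit \cite{KVW,Maekawa}. The successive enlargement of the set of forces that can be imitated is in the spirit of \cite{AS}, and uniform flows were used in \cite{NR} to carry forces into a control region on the torus. To our knowledge the nesting of pulses is new.

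The approximate version of Lions' question has a positive answer as well.

\begin{corollary}\label{cor1}
For all $T>0$, $\eps>0$ and $u_0,u_1\in H(\Omega)$, system \eqref{A1}-\eqref{A4} has a solution with $\|u(T)-u_1\|_{L^2(\Omega)}\le\eps$.
\end{corollary}

The proof uses the fact that the uncontrolled walls are flat and parallel. We do not settle Lions' problem for a general domain.

Section 2 contains the proof of Theorem \ref{thm1}. We move to a periodic channel, construct the pulses (Proposition \ref{prop-pulse}), and study their action on analytic states (Propositions \ref{prop-out}, \ref{prop-weight} and \ref{prop-shift}). This yields the approximate controllability in the periodic channel (Theorem \ref{thm2}), from which Theorem \ref{thm1} follows. Corollary \ref{cor1} is proved in Section 3.

\section{Proof of Theorem \ref{thm1}}

\subsection{Reduction to a periodic channel}
Let $\T=\R/2L\Z$, $\cC=\T^{d-1}\times(-1,1)$ and $\omega=\{(x,y)\in\cC;\ L<x_1<2L\}$. We consider
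\begin{equation}\label{B1}
u_t+\dv(u\otimes u)-\Delta u+\nabla p=f,\quad \dv u=0\quad\text{in }\cC,\qquad u=0\ \text{ for }y=\pm1,
\end{equation}
with $p$ periodic in $x$. A control $f$ is called \emph{admissible} if it is the sum of a field supported in $\omega$ and of a horizontal vector depending only on $t$, both smooth in $(x,y)$ and piecewise smooth in $t$. Such an $f$ is a gradient in $\Omega$. Hence the restriction to $\Omega$ of a solution of \eqref{B1} satisfies \eqref{A1}-\eqref{A3}.

We expand real fields as $u=\sum_ku_k(y)e^{ik\cdot x}$, with $k\in(\pi/L)\Z^{d-1}$, and identify $k$ with $(k,0)\in\R^d$. Set $\nabla_k=ik+e_d\partial_y$ and $\Delta_k=\partial_y^2-|k|^2$, and let $\|\cdot\|$ be the $L^2$ norm in $y$. For a vector $v$, the notation $v_d$ stands for its vertical component. Let
\[
H_k=\{v\in L^2(-1,1;\C^d);\ \nabla_k\cdot v=0,\ v_d(\pm1)=0\}.
\]
The smooth compactly supported elements are dense in $H_k$. Our state space is
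\[
\cA_0=\Big\{u;\ u_k\in H_k\text{ for all }k,\ \ \|u\|_{\cA_0}:=\sum_k\|u_k\|<\infty\Big\}.
\]
For a time interval $I=[t_0,t_1]$ and a function $v(t,y)$ attached to the frequency $k$, we set
\[
\|v\|_E=\sup_{t\in I}\|v(t)\|+\|\nabla_kv\|_{L^2L^2}.
\]
We denote by $\cX(I)$ the space of the $u$ such that $u_k\in C(I;H_k)\cap L^2(I;H^1_0)$ for all $k$ and $\|u\|_{\cX}:=\sum_k\|u_k\|_E<\infty$. Since $\|v\|_{L^\infty}^2\le\|v\|\,\|v_y\|$ on $H^1_0(-1,1)$, we have
\[
\cX(I)\subset C(I;\cA_0)\cap L^2(I;H^1(\cC))\cap L^4(I;L^\infty(\cC)).
\]
The same inequality gives $\|v\|_{L^2L^\infty}\le|I|^{1/4}\|v\|_E$. Therefore, for any Lipschitz function $\kappa(t,y)\ge0$,
\begin{equation}\label{B2}
\sum_k\|e^{\kappa|k|}(v\otimes w)_k\|_{L^2L^2}\le|I|^{1/4}\Big(\sum_k\|e^{\kappa|k|}v_k\|_E\Big)\Big(\sum_k\|e^{\kappa|k|}w_k\|_E\Big).
\end{equation}

For $u_0\in\cA_0$, let $\cR(u_0)$ be the set of the $u_1\in\cA_0$ with the following property. For every $\eps>0$, there are a time $t_1\in(0,\eps)$, an admissible control, and a solution $u\in\cX([0,t_1])$ of \eqref{B1} such that $u(0)=u_0$ and $\|u(t_1)-u_1\|_{\cA_0}<\eps$.

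\begin{proposition}\label{prop-basic}\mbox{}
\begin{enumerate}
\item[(i)] Let $u\in\cX(I)$ solve \eqref{B1}. For $\tilde u_0$ close enough to $u(t_0)$ in $\cA_0$, the same control gives a unique solution $\tilde u\in\cX(I)$ with $\tilde u(t_0)=\tilde u_0$, and $\|\tilde u-u\|_{\cX}\le C\|\tilde u_0-u(t_0)\|_{\cA_0}$, where $C$ depends on $u$ and $I$.
\item[(ii)] For $u_0\in\cA_0$ and $f=0$, there is a solution $u\in\cX([0,t_1])$ with $u(0)=u_0$ for some $t_1>0$, and $\sum_ke^{t|k|}\|u_k(t)\|<\infty$ for $0\le t\le t_1$.
\item[(iii)] If $w\in\cA_0$ is an admissible control (independent of time), then $u_0+w\in\cR(u_0)$ for all $u_0\in\cA_0$.
\end{enumerate}
\end{proposition}

\begin{proof}
For the Stokes system with right-hand side $f+\dv F$, the energy identity gives
\begin{equation}\label{B3}
\|u_k\|_E\le C\big(\|u_k(t_0)\|+\|f_k\|_{L^1L^2}+\|F_k\|_{L^2L^2}\big).
\end{equation}
By \eqref{B2} with $\kappa=0$ and the contraction principle, \eqref{B1} is solvable on an interval whose length depends only on $\|u(t_0)\|_{\cA_0}+\sum_k\|f_k\|_{L^1L^2}$. Applying the same two estimates to $\tilde u-u$ on finitely many short intervals, we get (i).

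For (ii) we take $\kappa=t$, as in \cite{FT}. The weight adds to the energy identity the term $|k|\,\|\cdot\|^2\le\frac12\|\nabla_k\cdot\|^2+\frac12\|\cdot\|^2$, so that \eqref{B3} holds with this weight for $t\le1$.

For (iii), use the control $w/t_1$ on $[0,t_1]$ and let $t_1\to0$. The solution stays bounded in $\cX$, and the contribution of the nonlinear term is $O(t_1^{1/4})$. The solution of the Stokes system at time $t_1$ tends to $u_0+w$, because the Stokes semigroup is strongly continuous on $\cA_0$.
\end{proof}

The core of the paper is the next result, whose proof occupies Sections \ref{sec-pulse} to \ref{sec-nest}.

\begin{theorem}\label{thm2}
$\cR(u_0)=\cA_0$ for every $u_0\in\cA_0$.
\end{theorem}

\subsection{Shear flows and their flat output}\label{sec-pulse}
If $U$ solves \eqref{A5}, then $Ue_1$ solves \eqref{B1} with the admissible control $P(t)e_1$. We call such a $U$ a shear flow. Assume that $z$ is a smooth function on some interval, with
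\begin{equation}\label{C1}
|z^{(i)}(t)|\le M_0\,\frac{i!^{3/2}}{R^i}\qquad\forall i\ge0 .
\end{equation}
Since $3/2<2$, the series $\Theta[z]=\sum_{i\ge0}z^{(i)}(t)y^{2i}/(2i)!$ converges with all its derivatives, and it solves $\Theta_t=\Theta_{yy}$. Hence $U[z](t,y)=\Theta[z](t,1)-\Theta[z](t,y)$, which is the series \eqref{A6}, is a smooth shear flow, and
\begin{equation}\label{C2}
|U[z]|\le C(R)M_0.
\end{equation}
We fix a function $\varphi$ on $\R$ satisfying an estimate of the form \eqref{C1}, with $\varphi(t)=1$ for $t\le1/2$ and $\varphi(t)=0$ for $t\ge1$.

We also fix a real function $X\in C_c^\infty(0,2)$ such that
\begin{equation}\label{C3}
X(1)=1,\qquad X''\ge0\ \text{ on }[0,1].
\end{equation}
Let $K(\sigma,\xi)=(4\pi)^{-1/2}\xi\sigma^{-3/2}e^{-\xi^2/4\sigma}$ for $\sigma>0$, and $K=0$ for $\sigma\le0$. The function
\[
W(\sigma,\xi)=\int K(\sigma-\sigma',\xi)X'(\sigma')\,d\sigma'=\int K_\sigma(\sigma-\sigma',\xi)X(\sigma')\,d\sigma',\qquad\xi>0,
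\]
is smooth up to $\xi=0$. It solves $W_\sigma=W_{\xi\xi}$ with $W(\sigma,0)=X'(\sigma)$ and $W(0,\xi)=0$. Since $W_{\xi\xi}$ is the convolution in time of $K$ with $X''$, \eqref{C3} gives
\begin{equation}\label{C4}
W_{\xi\xi}\ge0\quad\text{and}\quad|W|+|W_\xi|+|W_{\xi\xi}|\le C_1e^{-\xi}\qquad\text{for }0\le\sigma\le1,\ \xi\ge0.
\end{equation}

Until the end of Section \ref{sec-shift}, two numbers $a\in(0,1/4)$ and $\ell\in(0,1]$ are fixed, and $\tau$ is a small parameter. Constants never depend on $\tau$ or $k$. Set
\[
h(t)=\frac\ell\tau X'\Big(\frac t\tau\Big),\qquad W^\tau(t,\xi)=\frac\ell\tau W\Big(\frac t\tau,\frac\xi{\sqrt\tau}\Big),
\]
so that $\int_0^\tau h=\ell$ and $\int_\tau^{2\tau}h=-\ell$. By homogeneity $|K_\sigma|+\xi|K_{\sigma\xi}|\le C(\sigma+\xi^2)^{-2}$ for $\sigma>0$, and hence
\begin{equation}\label{C5}
|W^\tau(t,\xi)|+\xi|W^\tau_\xi(t,\xi)|\le\frac{C\ell\tau}{(\tau+t+\xi^2)^2}\qquad\forall t,\xi\ge0 .
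\end{equation}
Let $\delta=\delta(y)=1-|y|$. Pick a smooth function $\chi$, with values in $[0,1]$, equal to $1$ on $[0,a/4]$ and to $0$ on $[a/2,\infty)$, and put
\[
U^0(t,y)=h(t)-\chi(\delta)W^\tau(t,\delta).
\]
Thus $U^0=h$ where $\delta\ge a/2$. By \eqref{C5},
\begin{equation}\label{C6}
m(t):=\sup_y\,\delta(y)|U^0_y(t,y)|\le\frac{C_0\ell\tau}{(\tau+t)^2},
\end{equation}
where $C_0$ does not depend on $\ell$.

\begin{proposition}\label{prop-pulse}
For $\tau$ small enough, there are a time $\theta=\theta(\tau)\ge8\tau$ and a smooth shear flow $U$ on $[0,\theta]$ such that $U(0,\cdot)=U(\theta,\cdot)=0$ and
\[
\theta\to0,\qquad\sup_{[0,\theta]\times[-1,1]}|U-U^0|\to0\qquad\text{as }\tau\to0 .
\]
\end{proposition}

\begin{proof}
Let $\theta\in(0,1)$ and $\tau\le\theta/8$. The function $\Theta(t,y)=W^\tau(t,1-y)+W^\tau(t,1+y)$ is even in $y$ and solves the heat equation. On $[0,\theta/2]$ we take $U(t,y)=\Theta(t,1)-\Theta(t,y)$. This is a shear flow starting from rest, and by \eqref{C5}
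\[
U-U^0=W^\tau(t,2)-W^\tau(t,2-\delta)-(1-\chi(\delta))W^\tau(t,\delta)=O(\tau).
\]
Its flat output is
\[
z(t):=\Theta(t,0)=2\ell\int_0^{2\tau}K_\sigma(t-t',1)X(t'/\tau)\,dt'.
\]
For $t>2\tau$ the function $\Theta(t,\cdot)$ is entire and even, with $\partial_y^{2i}\Theta(t,0)=z^{(i)}(t)$. Thus $\Theta=\Theta[z]$ for those times. Since $K(\cdot,1)$ is analytic on $(0,\infty)$, we have $|z^{(i)}|\le C_\theta\,\tau\,i!/R_\theta^i$ on $[\theta/2,\theta]$.

On $[\theta/2,\theta]$ we take $U=U[\varphi(\cdot/\theta)z]$. The two pieces match to infinite order at $\theta/2$, and $U(\theta,\cdot)=0$. On this second interval $|U|\le C'_\theta\tau$ by Leibniz' rule and \eqref{C2}, while $|U^0|\le C\tau/\theta^2$ by \eqref{C5}. It remains to let $\theta(\tau)$ tend to $0$ so slowly that $(C'_\theta+\theta^{-2})\tau\to0$.
\end{proof}

We call $U$ the pulse, and $P(t)e_1$, with $P=U_t-U_{yy}$, the control of the pulse.

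\subsection{The linearized system}
At the frequency $k$, the system linearized around $U^0e_1$ is
\begin{equation}\label{D1}
v_t+ik_1U^0v+v_dU^0_ye_1-\Delta_kv+\nabla_kq=g,\qquad\nabla_k\cdot v=0,\qquad v(t,\pm1)=0 .
\end{equation}
Let $S_k(t,t')$ be its evolution operator on $H_k$ for $g=0$. Hardy's inequality and the divergence condition give $\|v_d/\delta\|\le2\|\partial_yv_d\|\le2|k|\,\|v\|$, so that
\begin{equation}\label{D2}
\|U^0_yv_d\|\le2m(t)|k|\,\|v\| .
\end{equation}
When $g=0$, the energy identity yields
\begin{equation}\label{D3}
\frac d{dt}\|v\|\le\|U^0_yv_d\|,\qquad\text{and hence}\qquad\|S_k(t,t')\|\le\exp\Big(2|k|\int_{t'}^tm\Big).
\end{equation}
During the outward shift this bound can be much improved.

\begin{proposition}\label{prop-out}
For every $\eps>0$ there is a constant $A$ such that, for $\tau$ small enough and for all $k$,
\[
\|S_k(t,t')\|\le A\,e^{\eps|k|(t-t')/\tau},\qquad0\le t'\le t\le\tau .
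\]
\end{proposition}

We begin with the inviscid problem on the half-line. For $\alpha\ge0$, let $\cH_\alpha$ be the space of the locally absolutely continuous functions $\psi$ on $[0,\infty)$ with $\psi(0)=0$ and
\[
\|\psi\|_\alpha^2:=\int_0^\infty(|\psi'|^2+\alpha^2|\psi|^2)\,d\xi<\infty .
\]
The space $C_c^\infty(0,\infty)$ is dense in $\cH_\alpha$, and $D_\alpha:=\partial_\xi^2-\alpha^2$ is an isometry from $\cH_\alpha$ onto its dual. Moreover $|\psi(\xi)|\le\sqrt\xi\,\|\psi\|_\alpha$.

\begin{lemma}\label{lem-ray}
Let $V$ be a smooth concave function on $[0,\infty)$ with $|V'|+|V''|\le C_1e^{-\xi}$, and let $\alpha\ge0$ and $\beta\in[-1,1]$. If $\psi:[0,N]\to\cH_\alpha$ is weakly continuous and solves
\begin{equation}\label{D4}
(\partial_s+i\beta V)D_\alpha\psi=i\beta V''\psi
\end{equation}
in the sense of distributions, then $\|\psi(s)\|_\alpha\le C(1+s)^2\|\psi(0)\|_\alpha$, where $C$ depends only on $C_1$.
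\end{lemma}

\noindent{\em Proof of Lemma \ref{lem-ray}.}
Assume that $\|\psi(0)\|_\alpha=1$, the zero datum being covered by the same estimates. Let $\gamma$ solve $\gamma_s+i\beta V\gamma=i\beta\psi$ with $\gamma(0)=0$. Integrating \eqref{D4}, we find $\psi=\psi_1+\psi_2$, where $\psi_1(s),\psi_2(s)\in\cH_\alpha$ are defined by
\[
D_\alpha\psi_1=e^{-i\beta sV}D_\alpha\psi(0),\qquad D_\alpha\psi_2=V''\gamma .
\]
Multiplication by $e^{i\beta sV}$ has norm at most $1+Cs$ on $\cH_\alpha$, so that $\|\psi_1(s)\|_\alpha\le1+Cs$ by duality. Put $|g|_*^2=-\int V''|g|^2d\xi$. This is nonnegative by concavity, and $|g|_*\le C\|g\|_\alpha$. By duality again, $\|\psi_2\|_\alpha\le C|\gamma|_*$. The number $\int V''\gamma\,\overline{\psi_2}\,d\xi=-\|\psi_2\|_\alpha^2$ is real. Consequently
\[
\frac12\frac d{ds}|\gamma|_*^2=-\operatorname{Re}\Big(i\beta\int V''\psi\,\bar\gamma\,d\xi\Big)=-\operatorname{Re}\Big(i\beta\int V''\psi_1\bar\gamma\,d\xi\Big)\le C(1+s)|\gamma|_* .
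\]
Thus $|\gamma(s)|_*\le C(1+s)^2$, and the lemma follows.\qed

\begin{proof}[Proof of Proposition \ref{prop-out}]
We claim that there is a constant $C_2$ with the following property. For every $N\ge1$, there are $k_0,\tau_0>0$ such that
\begin{equation}\label{D5}
\|S_k(t+N\tau/|k|,t)\|\le C_2(1+N)^3
\end{equation}
whenever $|k|\ge k_0$, $\tau\le\tau_0$ and $[t,t+N\tau/|k|]\subset[0,\tau]$.

The claim implies the proposition. Indeed, choose $N$ with $C_2(1+N)^3\le e^{\eps N}$. If $|k|\ge k_0$, cut $[t',t]$ into intervals of length $N\tau/|k|$ and a shorter one, on which \eqref{D3} and \eqref{C6} give the bound $e^{2C_0N}$. If $|k|<k_0$, they give the bound $e^{2C_0k_0}$ on the whole interval.

To prove the claim, fix $N$ and consider sequences $k^n$, $\tau_n$, $t_n$ as above, with $|k^n|\to\infty$ and $\tau_n\to0$. Let $v^n$ solve \eqref{D1} with $g=0$ and $\|v^n(t_n)\|=1$. It is enough to show that, along a subsequence, the upper limit of $\|v^n(t_n+N\tau_n/|k^n|)\|$ is at most $C(1+N)^3$, with $C$ independent of $N$ and of the sequences. We may assume that
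\[
\frac{t_n}{\tau_n}\to\sigma\in[0,1],\qquad\beta_n:=\frac{\ell k^n_1}{|k^n|}\to\beta\in[-1,1],\qquad\alpha_n:=|k^n|\sqrt{\tau_n}\to\alpha\in[0,\infty].
\]
In the lower half of the channel, we set
\[
t=t_n+\frac{\tau_ns}{|k^n|},\quad y=-1+\sqrt{\tau_n}\,\xi,\qquad V_n(s,\xi)=\frac{\tau_n}\ell U^0(t,y),\quad\psi_n(s,\xi)=\frac{\tau_n^{1/4}}{\alpha_n}v^n_d(t,y),
\]
for $0\le s\le N$ and $0\le\xi\le\tau_n^{-1/2}$. Then $\psi_n(s,0)=0$ and, by the divergence condition and \eqref{D3},
\begin{equation}\label{D6}
\int_0^{\tau_n^{-1/2}}(|\partial_\xi\psi_n|^2+\alpha_n^2|\psi_n|^2)\,d\xi\le\|v^n(t)\|^2\le e^{4C_0s}.
\end{equation}
The functions $V_n$ converge, locally uniformly with their derivatives, to $V=X'(\sigma)-W(\sigma,\cdot)$. By \eqref{C4}, $V$ satisfies the assumptions of Lemma \ref{lem-ray}, and $|\partial_\xi V_n|\le Ce^{-\xi}$. In the new variables, the first inequality in \eqref{D3} gives
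\begin{equation}\label{D7}
\|v^n(t_n+N\tau_n/|k^n|)\|\le1+J_n+J_n',\qquad J_n:=\int_0^N\|\psi_n\,\partial_\xi V_n\|_{L^2(0,\tau_n^{-1/2})}\,ds,
\end{equation}
where $J'_n$ is the same quantity for the upper half of the channel. By symmetry it suffices to estimate $J_n$. If $\alpha=\infty$, then $J_n\to0$ by \eqref{D6}.

Assume that $\alpha<\infty$. Eliminating the pressure in \eqref{D1}, we get the Orr--Sommerfeld equation $(\partial_t+ik_1U^0)\Delta_kv_d-ik_1U^0_{yy}v_d=\Delta_k^2v_d$, which becomes
\begin{equation}\label{D8}
(\partial_s+i\beta_nV_n)D_{\alpha_n}\psi_n-i\beta_n(\partial_\xi^2V_n)\psi_n=|k^n|^{-1}D_{\alpha_n}^2\psi_n .
\end{equation}
By \eqref{D6} and \eqref{D8}, for each $g\in C_c^\infty(0,\infty)$ the functions $s\mapsto\langle D_{\alpha_n}\psi_n(s),g\rangle$ are uniformly Lipschitz. Along a subsequence, $D_{\alpha_n}\psi_n(s)$ therefore converges in the sense of distributions for every $s$. For fixed $s$, the sequence $\psi_n(s)$ is relatively compact for the locally uniform convergence by \eqref{D6}, and its limit points belong to $\cH_\alpha$. Since $D_\alpha$ is injective on $\cH_\alpha$, there is only one limit point $\psi(s)$.

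The map $\psi$ is bounded and weakly continuous in $\cH_\alpha$, and $\|\psi(0)\|_\alpha\le1$. It solves \eqref{D4}, because the right-hand side of \eqref{D8} tends to $0$ in the sense of distributions. Since $|\psi_n|\le e^{2C_0N}\sqrt\xi$, dominated convergence and Lemma \ref{lem-ray} give
\[
J_n\to\int_0^N\|V'\psi(s)\|_{L^2(0,\infty)}\,ds\le C\int_0^N\|\psi(s)\|_\alpha\,ds\le C(1+N)^3 ,
\]
with $C$ depending only on $C_1$. Together with \eqref{D7}, this proves \eqref{D5}.
\end{proof}

We now introduce the weights. Pick a smooth function $\eta:\R\to[0,1]$ with $|\eta'|\le2/a$, equal to $1$ where $\delta(y)\le a$ (in particular for $|y|\ge1$), and to $0$ where $\delta(y)\ge2a$. For $0\le\rho\le a/4$, let
\[
\cA_\rho=\Big\{u\in\cA_0;\ \|u\|_{\cA_\rho}:=\sum_k\|e^{\rho\eta|k|}u_k\|<\infty\Big\}.
\]
This space is invariant by horizontal translations. It contains the smooth shear profiles, and all the smooth divergence-free fields supported in $\{\delta\ge2a\}$.

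\begin{proposition}\label{prop-weight}
Let $I=[t_0,t_1]\subset[0,\theta]$. Assume that a continuous function $\mu>0$ and a constant $A$ satisfy, for all $k$ and all $t'\le t$ in $I$,
\begin{equation}\label{E1}
m(t)\le A\mu(t),\qquad\|S_k(t,t')\|\le A\exp\Big(\frac{|k|}2\int_{t'}^t\mu\Big).
\end{equation}
Let $\rho:I\to[0,a/4]$ satisfy $\rho'=-\mu$, and let $\phi(t,y)=\rho(t)\eta(y)|k|$. Then the solution of \eqref{D1} with $g=\nabla_k\cdot F$ satisfies
\begin{equation}\label{E2}
\|e^\phi v\|_E\le C\big(\|(e^\phi v)(t_0)\|+\|e^\phi F\|_{L^2L^2}\big),
\end{equation}
where $C$ depends only on $A$, $a$ and $L$.
\end{proposition}

\begin{proof}
\emph{Step 1: a weight independent of $y$.} Let $H^{-1}$ be the dual of $H^1_0(-1,1)$, the latter being normed by $\|\nabla_k\cdot\|$. We prove that, for any $g$,
\begin{equation}\label{E3}
\|e^{\rho|k|}v\|_E\le CQ_0,\qquad Q_0:=\|(e^{\rho|k|}v)(t_0)\|+\|e^{\rho|k|}g\|_{L^2H^{-1}} .
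\end{equation}
For $k=0$ we have $v_d=0$, and this is the energy estimate. Let $k\ne0$. The function $\tilde v=e^{\rho|k|}v$ solves \eqref{D1} with the source $e^{\rho|k|}g$ and with the additional term $\mu|k|\tilde v$ on the left. Let $v^1$ solve the same problem, with the same data, but without the term containing $U^0_y$. Introduce the variable $s=|k|\int_{t_0}^t\mu$. The energy identity for $v^1$ gives
\[
\int\|v^1\|^2ds=\int_I\mu|k|\,\|v^1\|^2dt\le CQ_0^2.
\]
The difference $v^2=\tilde v-v^1$ solves the full problem with zero initial datum and source $-v^1_dU^0_ye_1$. Duhamel's formula, \eqref{D2} and \eqref{E1} yield
\[
\|v^2(s)\|\le2A^2\int_0^se^{-(s-s')/2}\|v^1(s')\|\,ds' .
\]
By Young's inequality, $\int\|\tilde v\|^2ds\le CQ_0^2$. In the energy identity for $\tilde v$, the contribution of the term containing $U^0_y$ is at most $2A\int\|\tilde v\|^2ds$. This gives \eqref{E3}.

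\emph{Step 2: the weight $\phi$.} For $k=0$, \eqref{E2} follows from \eqref{E3}. Let $k\neq0$, and let $Q$ be the sum of the two norms on the right of \eqref{E2}. Note that $\phi_t\le0$ and $|\phi_y|\le|k|/2$. Extend $F$ and $v(t_0)$ by zero to $y\in\R$; the extension of $v(t_0)$ is divergence free. On the whole line, put
\[
\pi_0=\Delta_k^{-1}\nabla_k\cdot(\nabla_k\cdot F),\qquad G=F-\pi_0\,\mathrm{Id}.
\]
The operator $\Delta_k^{-1}$ is the convolution with $-e^{-|k||y|}/(2|k|)$. Hence $\pi_0$ is the sum of the entry $F_{dd}$ and of convolutions of the entries of $F$ with kernels bounded by $|k|e^{-|k||y|}$. It follows that $\|e^\phi\pi_0\|+\|e^\phi G\|\le C\|e^\phi F\|$. Let $b$ solve
\[
b_t+ik_1h(t)b-\Delta_kb=\nabla_k\cdot G\quad\text{for }y\in\R,\qquad b(t_0)=v(t_0).
\]
Then $\nabla_k\cdot b=0$. We multiply the equation by $e^{2\phi}\bar b$ and use
\[
\operatorname{Re}\langle-\Delta_kb,e^{2\phi}b\rangle=\|\nabla_k(e^\phi b)\|^2-\|\phi_ye^\phi b\|^2\ge\tfrac34\|\nabla_k(e^\phi b)\|^2 .
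\]
This gives $\|e^\phi b\|_E\le CQ$, the norms being taken over $\R$.

Let $\zeta(y)$ be smooth, equal to $0$ where $\delta\le a/2$ and to $1$ where $\delta\ge a$. The operator
\[
Zb=\zeta b+\zeta'b_d\,\frac{ik}{|k|^2}
\]
preserves the condition $\nabla_k\cdot b=0$, and $\|e^\phi Zb\|_E\le CQ$. On the support of $\zeta$ we have $U^0=h$ and $U^0_y=0$. Therefore $c=v-Zb$ solves \eqref{D1}, with the pressure $q-\zeta\pi_0$ and the source
\[
g_c=(1-\zeta)\nabla_k\cdot F-\zeta'\pi_0e_d-\zeta'(\nabla_k\cdot G)_d\,\frac{ik}{|k|^2}+[\partial_y^2,Z]b .
\]
The commutator is a first-order operator whose coefficients are supported in the support of $\zeta'$. Thus $g_c$ and $c(t_0)$ are supported in $\{\delta\le a\}$, where $\phi=\rho|k|$. Since $|k|\ge\pi/L$, we obtain
\[
\|(e^{\rho|k|}c)(t_0)\|+\|e^{\rho|k|}g_c\|_{L^2H^{-1}}\le CQ .
\]
Step 1 gives $\|e^{\rho|k|}c\|_E\le CQ$. As $\phi\le\rho|k|$ and $|\phi_y|\le|k|/2$, this implies $\|e^\phi c\|_E\le CQ$, and \eqref{E2} follows.
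\end{proof}

\subsection{Action of a pulse on the nonlinear system}\label{sec-shift}

\begin{proposition}\label{prop-shift}
Consider \eqref{B1} with the control of the pulse $U$.
\begin{enumerate}
\item[(i)] Let $0\le\rho_1<\rho_0\le a/4$ and $u_0\in\cA_{\rho_0}$. For $\tau$ small, there is a solution $u\in\cX([0,\tau])$ with $u(0)=u_0$, and
\[
u(\tau)-U(\tau)e_1\to u_0(\cdot-\ell e_1)\quad\text{in }\cA_{\rho_1}\text{ as }\tau\to0 .
\]
\item[(ii)] Let $2C_0\ell\le\rho_0\le a/4$, and assume that $v^\tau\to v^0$ in $\cA_{\rho_0}$ as $\tau\to0$. For $\tau$ small, there is a solution $u\in\cX([\tau,\theta])$ with $u(\tau)=U(\tau)e_1+v^\tau$, and
\[
u(\theta)\to v^0(\cdot+\ell e_1)\quad\text{in }\cA_0\text{ as }\tau\to0 .
\]
\end{enumerate}
\end{proposition}

\begin{proof}
In case (i), take $I=[0,\tau]$, $\mu=(\rho_0-\rho_1)/\tau$ and $v^\tau=v^0=u_0$. Then \eqref{E1} holds with $A$ independent of $\tau$, by \eqref{C6} and Proposition \ref{prop-out} with $\eps=(\rho_0-\rho_1)/2$. In case (ii), take $I=[\tau,\theta]$, $\mu=4C_0\ell\tau/(\tau+t)^2$ and $\rho_1=0$. Then \eqref{E1} holds with $A=1$, by \eqref{C6} and \eqref{D3}, and $\int_I\mu\le2C_0\ell$. In both cases we write $I=[t_0,t_1]$, and the function $\rho(t)=\rho_0-\int_{t_0}^t\mu$ satisfies $\rho\ge\rho_1$ on $I$.

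We look for $u$ in the form $Ue_1+v$, with $v(t_0)=v^\tau$. The modes of $v$ have to solve \eqref{D1} with $g=\nabla_k\cdot F_k$, where
\[
F=-v\otimes v-(U-U^0)(e_1\otimes v+v\otimes e_1).
\]
Let $[v]=\sum_k\|e^{\rho\eta|k|}v_k\|_E$; this norm controls $\|v\|_{\cX}$. By \eqref{B2},
\[
\sum_k\|e^{\rho\eta|k|}F_k\|_{L^2L^2}\le|I|^{1/4}[v]^2+2|I|^{1/2}\sup|U-U^0|\;[v],
\]
and differences are estimated in the same way. The two coefficients tend to $0$ by Proposition \ref{prop-pulse}. By Proposition \ref{prop-weight} and the contraction principle, a solution exists for $\tau$ small, and $[v-v^{\rm lin}]\to0$, where $v^{\rm lin}_k(t)=S_k(t,t_0)v^0_k$.

It remains to find the limit of $v^{\rm lin}(t_1)$ in $\cA_{\rho_1}$. By \eqref{E2}, the $k$-th term of its norm is at most $C\|e^{\rho_0\eta|k|}v^0_k\|$, which is summable. So it suffices to prove, for fixed $k$ and $w\in H_k$, that
\begin{equation}\label{F1}
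S_k(t_1,t_0)w-\exp\Big(-ik_1\int_Ih\Big)w\to0\quad\text{in }L^2(-1,1).
\end{equation}
By \eqref{D3} and \eqref{C6}, the operators $S_k(t,t')$ are bounded uniformly in $\tau$. We may thus assume that $w$ is smooth and compactly supported. On its support, $U^0-h$ and $U^0_y$ are $O(\tau)$ by \eqref{C5}. Hence $\exp(-ik_1\int_{t_0}^th)w$ solves \eqref{D1} with a source bounded in $L^\infty L^2$, and the difference in \eqref{F1} is $O(|I|)$.

Finally, $\int_Ih=\ell$ in case (i), whereas $\int_Ih=-\ell$ and $U(\theta)=0$ in case (ii).
\end{proof}

\begin{remark}
The norm of the data decides how small $\tau$ must be, but it plays no role in the condition $2C_0\ell\le\rho_0$. This is what allows us to apply the proposition to a state which already contains the large boundary layers of other pulses.
\end{remark}

\subsection{Approximate controllability of the control problem \eqref{B1}}\label{sec-nest}
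We first show that a field supported in $\omega$ can be added to the state at any other horizontal position.

\begin{proposition}\label{prop-nest}
Let $w_0$ be a smooth divergence-free field with compact support in $\omega$, let $D>0$, and let $w=w_0(\cdot+De_1)$. Then $u_0+w\in\cR(u_0)$ for all $u_0\in\cA_0$.
\end{proposition}

\begin{proof}
Choose $a\in(0,1/4)$ such that $w_0$ is supported in $\{\delta\ge2a\}$. By Proposition \ref{prop-basic} (ii), an arbitrarily short free evolution changes $u_0$ arbitrarily little in $\cA_0$ and brings it into $\cA_r$ for some $r\in(0,a/4]$. It is therefore enough to treat the case $u_0\in\cA_r$, for an arbitrary such $r$.

Pick an integer $M$ so large that $\ell:=D/M$ satisfies $\ell\le1$ and $2C_0\ell\le r/2$. For $0\le j\le M$, put
\[
r_j=\frac r2\Big(1+\frac jM\Big),\qquad w_j=w_0(\cdot+j\ell e_1).
\]
We prove by induction on $j$ that
\begin{equation}\label{G1}
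u_0+w_j\in\cR(u_0)\qquad\text{for every }u_0\in\cA_{r_j}.
\end{equation}
The case $j=M$ is the desired conclusion, and the case $j=0$ follows from Proposition \ref{prop-basic} (iii).

Let $j\ge1$, and assume \eqref{G1} at the rank $j-1$. Let $u_0\in\cA_{r_j}$ and $\eps>0$. By Proposition \ref{prop-shift} (i), the control of the pulse on $[0,\tau]$ leads from $u_0$ to a state
\[
u^\tau=U(\tau)e_1+v^\tau\in\cA_{r_{j-1}},\qquad\text{with }v^\tau\to u_0(\cdot-\ell e_1)\text{ in }\cA_{r_{j-1}}.
\]
Consider the solution $\bar u$ on $[\tau,\theta]$ which starts from $u^\tau+w_{j-1}$ and is driven by the rest of the control of the pulse. We have $w_{j-1}\in\cA_{r_{j-1}}$ and $2C_0\ell\le r_{j-1}$. By Proposition \ref{prop-shift} (ii), $\bar u$ exists for $\tau$ small, and $\bar u(\theta)\to u_0+w_j$ in $\cA_0$. We now \emph{fix} $\tau$ so that
\[
\theta<\eps/2,\qquad\|\bar u(\theta)-u_0-w_j\|_{\cA_0}<\eps/2 .
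\]
By Proposition \ref{prop-basic} (i), there is $\eps'\in(0,\eps/2)$ with the following property: from any state at a distance less than $\eps'$ from $u^\tau+w_{j-1}$ in $\cA_0$, the same control leads to a state at a distance less than $\eps/2$ from $\bar u(\theta)$. By the induction hypothesis applied to $u^\tau$, such a state can be reached from $u^\tau$ in a time less than $\eps'$.

We apply successively the control of the pulse on $[0,\tau]$, the control given by the induction hypothesis, and the control of the pulse on $[\tau,\theta]$, the last one being delayed accordingly. This admissible control leads from $u_0$, in a time less than $\eps$, to a state at a distance less than $\eps$ from $u_0+w_j$. Thus \eqref{G1} holds at the rank $j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Let $\mathcal W$ be the set of the $w\in\cA_0$ such that $u_0+w\in\cR(u_0)$ for all $u_0\in\cA_0$. It is closed. It is also stable by addition: to add $w+w'$, one adds $w$ approximately, and then adds $w'$ to the state actually reached. By Proposition \ref{prop-basic} (iii), $\mathcal W$ contains the constant horizontal fields.

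Let $B$ be a smooth antisymmetric matrix field with compact support in $\cC$. The field $\dv B$, with components $\sum_l\partial_lB_{jl}$, is divergence free. Applying to $B$ a partition of unity in $x_1$, subordinate to arcs of length less than $L$, we write $\dv B$ as a finite sum of fields covered by Proposition \ref{prop-nest}. Hence $\dv B\in\mathcal W$.

If $k\ne0$ and $w\in H_k$ is smooth and compactly supported, then $we^{ik\cdot x}=\dv B$ with
\[
B_{jl}=-i|k|^{-2}(k_lw_j-k_jw_l)\,e^{ik\cdot x}\qquad(k_d=0).
\]
If $w\in H_0$ is smooth, compactly supported and of mean zero, then $w=\dv B$ with $B_{jd}=-B_{dj}=\int_{-1}^yw_j$ and the other entries equal to zero. Finite sums of the real parts of these fields and of constant horizontal fields are dense in $\cA_0$. Therefore $\mathcal W=\cA_0$.
\end{proof}

\subsection{End of the proof of Theorem \ref{thm1}}\label{sec-end}
We shall use the local null controllability theorem of Imanuvilov \cite{Ima} (see also \cite{FGIP}), in the following form. Let $\cO\subset\R^d$ be a smooth bounded connected open set, let $\omega_0\subset\cO$ be a nonempty open set, and let $T_0>0$. There is $\eps_0>0$ such that every divergence-free field of norm at most $\eps_0$ in $H^1_0(\cO)^d$ can be steered to $0$ in time $T_0$, for the Navier--Stokes equations in $\cO$ with the no-slip condition, by a force in $L^2((0,T_0)\times\omega_0)^d$. The trajectory is a strong solution; it belongs to $C([0,T_0];H^1_0)\cap L^2(0,T_0;H^2)$, and hence to $L^4(0,T_0;L^\infty)$.

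\emph{Step 1: extension and regularization.} For each $j\le d-1$, extend the $j$-th component of $u_0$ as an even function of $x_j$ and the other components as odd functions of $x_j$, with period $2L$. The resulting field is divergence free in $\cC$ and tangent to the walls. Indeed, its integral against the gradient of a function smooth in $\overline\cC$ equals the integral over $\Omega$ of $u_0\cdot\nabla q$, where $q$ is the antisymmetrization of that function in each $x_j$, and $q$ vanishes on $\Gamma_c$.

We follow a Leray solution of \eqref{B1}, with $f=0$, until a time at which it belongs to $H^1_0(\cC)^d$. We continue with the local strong solution until a time at which it belongs to $H^2(\cC)^d$ (see e.g. \cite{ConF}). This can be done before the time $\min(t_*,T/8)$. The state is then in $\cA_0$, by the Cauchy--Schwarz inequality.

\emph{Step 2: approximate null control.} Let $\eps>0$ be small. By Theorem \ref{thm2}, in a further time less than $T/8$ we reach a state of norm less than $\eps$ in $\cA_0$. By Proposition \ref{prop-basic} (i), applied to the zero solution, the free solution issued from this state exists for a time $T/8$ and has norm $O(\eps)$ in $\cX$. At some time in that interval it takes a value $u_*$ with $\|u_*\|_{H^1_0(\cC)}\le C\eps$, where $C$ does not depend on $\eps$.

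\emph{Step 3: exact null control.} Let $\cO$ be a smooth bounded connected open set which coincides with the slab $\R^{d-1}\times(-1,1)$ near $\overline\Omega$, and such that $\cO\setminus\overline\Omega$ is a connected Lipschitz domain. One can take a ring-shaped pipe if $d=2$, and a large piece of the slab with rounded edges if $d=3$. Let $\chi_0$ be a smooth function equal to $1$ near $\overline\Omega$ and supported in a small neighbourhood of $\overline\Omega$. Viewing $u_*$ as a periodic field on the slab, we have $\chi_0u_*\in H^1_0(\cO)^d$. The divergence of this field has mean zero and is supported in $\cO\setminus\overline\Omega$. We remove it with Bogovski\u{\i}'s operator in that domain \cite[Section III.3]{Galdi}. This gives a divergence-free field in $H^1_0(\cO)^d$, of norm at most $C\eps$, equal to $u_*$ in $\Omega$.

For $\eps$ small enough, the local theorem with $\omega_0=\cO\setminus\overline\Omega$ and $T_0=T/8$ steers this field to $0$. The force vanishes in $\Omega$. We then keep $u=0$ until the time $T/2$.

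\emph{Step 4: from rest to $\bar U$.} The functions $g_i$, $i\ge1$, form a basis of the even polynomials vanishing at $1$. Write $\bar U=\sum_{i=1}^na_ig_i$, and take the flat output
\[
z(t)=\big(1-\varphi(t/T)\big)\sum_{i=1}^na_i\frac{(t-T)^i}{i!},\qquad t\in[T/2,T].
\]
It satisfies \eqref{C1}, and all its derivatives vanish at $T/2$. Moreover $z^{(i)}(T)=a_i$ for $1\le i\le n$ and $z^{(i)}(T)=0$ for $i>n$. Thus $U[z]e_1$ goes from $0$ to $\bar Ue_1$.

Restricting all these trajectories to $\Omega$ and putting them end to end, we obtain a solution of \eqref{A1}-\eqref{A4} with $u(T)=\bar Ue_1$. Every piece after the initial Leray solution belongs to $L^4L^\infty$. Theorem \ref{thm1} is proved.\qed

\section{Proof of Corollary \ref{cor1}}
Extend $u_1$ to $\cC$ by reflection, as in Step 1 of Section \ref{sec-end}. Truncating its Fourier series in $x$, we find $\tilde u_1\in\cA_0$ with $\|\tilde u_1-u_1\|_{L^2(\Omega)}\le\eps/2$. By Theorem \ref{thm2}, there is a controlled trajectory of \eqref{B1}, of some duration $t_1<T/2$, which starts from $0$ and ends at a distance at most $\eps/2$ from $\tilde u_1$ in $L^2(\Omega)^d$. We steer $u_0$ to rest on $[0,T/2]$ by Theorem \ref{thm1}, stay at rest until the time $T-t_1$, and then follow the restriction of this trajectory to $\Omega$.\qed

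\end{document}
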